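\documentclass{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\sss}{\mathfrak{s}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bq}{\mathbf{q}}
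\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\rel}{_{\mathrm{rel}}}
\newcommand{\cc}{{}^\circ}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Reduction to depth zero for arbitrary Bernstein blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field, with no restriction on ramification or on the residual characteristic. We show that every Bernstein block of $G$ is the module category of an affine Hecke algebra extended by a twisted group algebra, and that the parameters are integral powers of the order of the residue field. We deduce that the center of every block is isomorphic to the center of a depth-zero block of a possibly disconnected reductive group. The blocks themselves can be taken equivalent, except possibly for some blocks of $E_7$, $E_8$ and the quaternionic classical groups. In every residual characteristic, connected groups do not suffice, even for the center.
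\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Let $F$ be a non-archimedean local field whose residue field has characteristic $p$ and order $q$, and let $G$ be a connected reductive $F$-group. The category of smooth complex representations of $G(F)$ is the product of its Bernstein blocks $\Rep^\sss(G)$, indexed by inertial classes $\sss=[M,\sigma]_G$ \cite{Be}. Blocks of depth zero are governed by finite reductive groups, and their Hecke algebras are known \cite{Mo,AFMO1}. One would therefore like to identify each block, or at least its center $\ZZ^\sss$, with that of a depth-zero block of another group.

Adler and Mishra \cite[Theorem 1.5]{AM} did this for the centers of regular blocks, under restrictions on $p$. Adler, Fintzen, Mishra and Ohara \cite{AFMO2} then obtained an equivalence of categories for every block with a Kim--Yu type. This covers all blocks when $G$ is tamely ramified and $p$ does not divide the order of the Weyl group. Dat and Fintzen \cite{DF} extended the equivalence to coefficients in $\overline\Z[1/p]$. These results all rest on Yu's construction, and in each of them the new group is a twisted Levi subgroup of $G$.

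We treat arbitrary $F$, $G$ and $\sss$. In this generality the new group has to be allowed to be disconnected, and we do not realize it inside $G$.

\subsection{Bernstein center}

\begin{thm}\label{thm:center}
For every $F$, $G$ and $\sss$, there is a possibly disconnected reductive $F$-group $G^0$, with split identity component, and a depth-zero block of $G^0(F)$ whose center is isomorphic to $\ZZ^\sss$. The Hecke algebras of the two blocks, in the form \eqref{eq:hecke} below, differ only in their parameters.
\end{thm}

For no $F$ can one always take $G^0$ to be connected.

\begin{thm}\label{thm:counter}
Let $n\geq5$ be a power of $p$. Then $\mathrm{SL}_n(F)$ has a principal series block whose center is not isomorphic to the center of any depth-zero block of any connected reductive group over any local field of residual characteristic $p$.
\end{thm}

For $p\geq5$, the group $\mathrm{SL}_p$ satisfies \cite[Hypothesis 5.1]{AM}. So that hypothesis has to be strengthened to exclude this case.

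\subsection{Hecke algebra isomorphism}
Theorem \ref{thm:center} comes from the following description of all blocks.

\begin{thm}\label{thm:hecke}
Every block $\Rep^\sss(G)$ is equivalent to the category of right modules over an algebra
\begin{equation}\label{eq:hecke}
\HH(\Waff,\bq)\rtimes\C[\wh\Omega].
\end{equation}
Here $\Waff$ is an affine Weyl group, and $\C[\wh\Omega]$ is a twisted group algebra of a finitely generated, virtually abelian group acting by diagram automorphisms. Every parameter $\bq(s)$ is a positive integral power of $q$.
\end{thm}

This description was known for depth-zero and Kim--Yu types \cite{Mo,AFMO1,AFMO2}, and for particular families such as the classical groups \cite{He11}. For general blocks, Solleveld \cite{So1} described the finite-length representations by a family of graded Hecke algebras. His description of the whole block assumes that $\sigma$ restricts without multiplicity to the subgroup of $M$ generated by the compact subgroups, and it involves a cocycle that need not be scalar.

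The last sentence of Theorem \ref{thm:hecke} is the first half of a conjecture of Lusztig \cite{Lu20}, as formulated in \cite[Conjecture A]{So2}. The second half says that the exponents are those of a unipotent block. The conjecture was proved for many groups by Solleveld \cite{So2}, and by Ohara \cite{Oh} for tame groups when $p$ does not divide the order of the Weyl group.

\subsection{Equivalence of blocks}

\begin{thm}\label{thm:equiv}
If the second half of Lusztig's conjecture holds for $\sss$, then $\Rep^\sss(G)$ is equivalent to a depth-zero block of a possibly disconnected reductive $F$-group. In particular, for every $p$, there is such an equivalence in each of the following cases.
\begin{enumerate}[\upshape(a)]
\item No simple factor of $G$ has type $E_7$ or $E_8$, or comes from a hermitian or skew-hermitian form over a quaternion division algebra.
\item $\Waff$ has no component of type $\wt G_2$, or of type $\wt B_n$ or $\wt C_n$ with $n\geq2$. This holds, for example, whenever $M$ is a maximal Levi subgroup.
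\item $G$ is quasi-split and $M$ is a torus.
\end{enumerate}
\end{thm}

We have not proved the equivalence for all blocks. Outside these cases and those of \cite{AFMO2}, it still depends on the second half of Lusztig's conjecture.

Equivalences with blocks of disconnected groups go back to Roche \cite{Ro98} for principal series of split groups; see also Heiermann \cite{He17} for classical groups. Our use of intertwining operators follows \cite{He11,So1}, but we organize them by an extended affine Weyl group, as Morris does at depth zero. The study of the parameters adapts three ideas: they are ratios of dimensions, as for finite groups \cite{HL}; they are constrained $\ell$-adically, as in \cite{Da05}; and they satisfy congruences coming from Smith theory, in the spirit of \cite{TV}.

\section{Notation}

We often write $G$ for $G(F)$. Let $A_G$ be the maximal split central torus of $G$, and $\cc G$ the common kernel of the unramified characters. We write $I_P$ and $r_P$ for normalized parabolic induction and restriction, $\delta_P$ for the modulus character, and $\ind$ for compact induction.

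For a possibly disconnected reductive group, a \emph{block} is an indecomposable direct factor of the category of smooth representations. It has \emph{depth zero} if its objects have depth zero on the identity component.

If $\wh Y$ is a central extension of a group $Y$ by $\C^\times$, then $\C[\wh Y]$ denotes the corresponding twisted group algebra of $Y$. The Iwahori--Hecke algebra $\HH(W,\bq)$ of a Coxeter group has quadratic relations $(T_s-\bq(s))(T_s+1)=0$. Put
\[
\GG_{a,b}(X)=\frac{(aX-1)(bX+1)}{X^2-1}.
\]
Then $\GG_{a,b}(-X)=\GG_{b,a}(X)$, $\GG_{a,a}(X)=\GG_{a^2,1}(X^2)$, and $\GG_{a,b}(X)+\GG_{a,b}(X^{-1})=ab+1$.

\section{Review of the Bernstein center and of intertwining operators}

\subsection{Bernstein center}
Fix $\sss=[M,\sigma]_G$ and a parabolic subgroup $P=MU$. Put $\ttt=[M,\sigma]_M$, and let $W^\sss$ be its stabilizer in $N_G(M)/M$. Choose an irreducible constituent $\cc\sigma$ of $\sigma|_{\cc M}$, and put
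\[
\Sigma=\ind_{\cc M}^M\cc\sigma,\qquad \AAA=\End_M(\Sigma),\qquad \HH=\End_G(I_P\Sigma).
\]

\begin{thm}[Bernstein; see \cite{Be,Ro09}]
The representations $\Sigma$ and $I_P\Sigma$ are finitely generated projective generators of $\Rep^\ttt(M)$ and $\Rep^\sss(G)$. Thus $\Rep^\sss(G)$ is equivalent to the category of right $\HH$-modules, via
\[
\pi\mapsto\Hom_G(I_P\Sigma,\pi)=\Hom_M(\Sigma,r_{\bar P}\pi).
\]
The center $\ZZ^\ttt$ of $\AAA$ is the ring of regular functions on the variety $\Irr^\ttt(M)$ of unramified twists of $\sigma$, and $\ZZ^\sss=(\ZZ^\ttt)^{W^\sss}$.
\end{thm}

Let $\FF$ be the field of fractions of $\ZZ^\sss$. A subscript $\FF$ denotes extension of scalars from $\ZZ^\sss$ to $\FF$. Thus $\ZZ^\ttt_\FF$ is the function field of $\Irr^\ttt(M)$. A map $(I_Q\Sigma)_\FF\to(I_{Q'}\Sigma)_\FF$ is \emph{holomorphic} if it takes $I_Q\Sigma$ into $I_{Q'}\Sigma$. Evaluating functions at $1$ shows that $\HH\cap\AAA_\FF=\AAA$.

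\subsection{The extended Weyl group}
Consider the group of pairs $(n,\phi)$, where $n\in N_G(M)$ and $\phi$ is a linear automorphism of the space of $\cc\sigma$ with $\phi\,\cc\sigma(m)\phi^{-1}=\cc\sigma(nmn^{-1})$. Let $\wh W$ be its quotient by the pairs $(m,\cc\sigma(m))$, $m\in\cc M$. It is a central extension by $\C^\times$ of a subgroup $\wt W$ of $N_G(M)/\cc M$. There is an exact sequence
\[
1\to\Lambda\to\wt W\to W^\sss\to1,
\]
where $\Lambda$ has finite index in $M/\cc M$. Let $\wh\Lambda$ be the preimage of $\Lambda$ in $\wh W$. Then $\AAA=\C[\wh\Lambda]$, and the center of $\wh\Lambda$ has finite index and spans $\ZZ^\ttt$.

Let $K$ be a special maximal compact subgroup in good position with respect to $M$. It contains representatives of $N_G(M)/M$. So $N_G(M)/\cc M$ is a semidirect product, and it acts faithfully by affine isometries on $\aaa=(M/\cc M)\otimes\mathbb{R}$.

For $\hat w=(n,\phi)$, choose $k\in K\cap nM$. For a parabolic subgroup $Q$ with Levi factor $M$, define $\lambda(\hat w)\colon I_Q\Sigma\to I_{wQ}\Sigma$ by
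\[
(\lambda(\hat w)f)(g)(m)=\phi\bigl(f(k^{-1}g)(n^{-1}mk)\bigr).
\]
This is independent of $k$, is $G$-equivariant, and is multiplicative in $\hat w$. On $\wh\Lambda$ it is the action of $\AAA$.

\subsection{Intertwining operators}
Let $\Phi$ be the set of indivisible roots of $A_M$, and $\Phi_Q$ the set of those that occur in $Q$. Each $\alpha\in\Phi$ defines a unipotent group $U_\alpha$, and a Levi subgroup $M_\alpha$ in which $M$ is maximal. Give $U_\alpha\cap K$ volume $1$, and use product measures.

The standard intertwining operators $J_{Q'|Q}\colon(I_Q\Sigma)_\FF\to(I_{Q'}\Sigma)_\FF$ have the following properties \cite[IV.1, IV.3]{Wa}.
\begin{enumerate}[(J1)]
\item If $f$ vanishes on the boundary of the cell $QQ'$, then $(J_{Q'|Q}f)(1)$ is the integral of $f$ over $U_{Q'}\cap\bar U_Q$. The integrand is compactly supported.
\item There are nonzero $j_\alpha=j_{-\alpha}\in\ZZ^\ttt_\FF$ such that $J_{Q''|Q'}J_{Q'|Q}=J_{Q''|Q}\prod j_\alpha$, the product being over $(\Phi_Q\cap\Phi_{Q''})\setminus\Phi_{Q'}$.
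\item If $Q$ and $Q'$ are adjacent along $\alpha$, then $J_{Q'|Q}$ is induced from $M_\alpha$.
\item $\lambda(\hat w)J_{Q'|Q}=J_{wQ'|wQ}\lambda(\hat w)$.
\end{enumerate}
The function $j_\alpha^{-1}$ is a constant multiple of Harish-Chandra's $\mu$-function of $M_\alpha$.

\begin{thm}[Silberger \cite{Si}; see {\cite[\S1]{So2}}]\label{thm:sil}
Either $j_\alpha$ is a positive constant, or
\[
j_\alpha=\gamma\,\GG_{a,b}(X)\,\GG_{a,b}(X^{-1})
\]
with $\gamma>0$, $a>1$ and $b\geq1$. Here $X$ is central in $\wh\Lambda$, and lies over a nontrivial element of the infinite cyclic group $(M\cap\cc M_\alpha)/\cc M$.
\end{thm}

In the second case we call $\alpha$ \emph{relevant}, and we write $\Phi\rel$ for the set of such roots. Replacing $X$ by $-X$ or $X^2$, and then possibly by its inverse, we arrange that $a>b\geq1$ and that $\alpha$ is positive on the image of $X$ in $\aaa$.

With this normalization, $j_\alpha$ determines the data. Indeed, the poles lie on $|X|=1$, and the zeros furthest out are the solutions of $X=a$. We write $X_\alpha,a_\alpha,b_\alpha,\gamma_\alpha$. By uniqueness these are $\wh W$-equivariant, and $X_{-\alpha}=X_\alpha^{-1}$.

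\section{Hecke algebra of an arbitrary block}

\subsection{Normalized operators}
Put $c_\alpha=\gamma_\alpha^{1/2}\GG_{a_\alpha,b_\alpha}(X_\alpha^{-1})$ if $\alpha$ is relevant, and $c_\alpha=j_\alpha^{1/2}$ otherwise. Then $c_\alpha c_{-\alpha}=j_\alpha$ and ${}^wc_\alpha=c_{w\alpha}$. Define
\[
R_{Q'|Q}=J_{Q'|Q}\prod_{\alpha\in\Phi_{Q'}\setminus\Phi_Q}c_\alpha^{-1},\qquad
J_{\hat w}=J_{P|wP}\lambda(\hat w),\qquad R_{\hat w}=R_{P|wP}\lambda(\hat w).
\]
By (J2), $R_{Q''|Q'}R_{Q'|Q}=R_{Q''|Q}$. By (J4), $\hat w\mapsto R_{\hat w}$ is therefore multiplicative. Put $d(w)=\dim PwP$, and fix a lift $\hat w$ of each $w\in W^\sss$.

\begin{lem}\label{lem:lead}
The $J_{\hat w}$ form a basis of the left $\AAA_\FF$-module $\HH_\FF$. If $h=\sum x_wJ_{\hat w}$ lies in $\HH$, and $d(w)$ is maximal subject to $x_w\neq0$, then $x_w\in\AAA$.
\end{lem}

\begin{proof}
Let $h=\sum x_vJ_{\hat v}$ be any nontrivial linear combination, and choose $w$ as in the statement. Take the union of the closures of the cells $Pv^{-1}P$ with $x_v\neq0$, and remove $Pw^{-1}P$. By the maximality of $d(w)$, what remains is closed. Let $f\in I_P\Sigma$ vanish on it.

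By (J1), $(hf)(1)=x_w(J_{\hat w}f)(1)$, and $(J_{\hat w}f)(1)$ can be any vector of $\Sigma$. Hence $h\neq0$, and $x_w\Sigma\subseteq\Sigma$ if $h\in\HH$. Finally, Frobenius reciprocity and the geometric lemma give $\dim_\FF\HH_\FF\leq|W^\sss|\dim_\FF\AAA_\FF$.
\end{proof}

So $\hat w\mapsto R_{\hat w}$ identifies $\C[\wh W]_\FF$ with $\HH_\FF$.

\subsection{Rank one}

\begin{defn}
Let $\alpha$ be relevant and simple for $Q$. An involution $\hat s\in\wh W$, represented in $\cc M_\alpha\setminus M$, is \emph{$\alpha$-good} if $c_\alpha(R_{Q|sQ}\lambda(\hat s)-1)$ is holomorphic.
\end{defn}

By (J3), this is a condition on $M_\alpha$, and does not depend on $Q$. By (J4), conjugation by $\hat w$ takes $\alpha$-good involutions to $w\alpha$-good ones.

\begin{lem}\label{lem:rankone}
\begin{enumerate}[\upshape(a)]
\item If $Q,Q'$ are adjacent along an irrelevant root, then $J_{Q'|Q}$ is an isomorphism $I_Q\Sigma\to I_{Q'}\Sigma$.
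\item If $\alpha$ is relevant, then there is an $\alpha$-good involution $\hat s$. The $\alpha$-good involutions are the $X_\alpha^k\hat s$, where $k$ is even if $b_\alpha>1$ and arbitrary if $b_\alpha=1$.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $G=M_\alpha$ and $\alpha\in\Phi_P$, and we drop the subscript $\alpha$. By the geometric lemma there is an exact sequence
\[
0\to\Sigma\to r_PI_{\bar P}\Sigma\to\Sigma'\to0.
\]
Here $\Sigma$ comes from the open cell, and $\Sigma'$ is zero or is the conjugate of $\Sigma$ by the nontrivial element of $N_G(M)/M$. The sequence splits, because $\Sigma'$ is projective. So there is a holomorphic operator whose difference from $J_{P|\bar P}$ factors through $\Sigma'$.

If $W^\sss=1$, the difference is zero. Then $J_{P|\bar P}$ is holomorphic, and by symmetry so is $J_{\bar P|P}$. So $j$ has no pole. It is thus constant by Theorem \ref{thm:sil}, and (a) holds.

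Otherwise choose $\hat s\in\wh W\setminus\wh\Lambda$. We obtain $r\in\AAA_\FF$ with $B=J_{\hat s}+r\in\HH$. Let $h$ generate $\Lambda\cap(\cc G/\cc M)$; then $s$ inverts $h$. If $x\in\wh\Lambda$ is central and lies over a nontrivial power of $h$, then
\[
r(x-{}^sx)=Bx-{}^sxB\in\HH\cap\AAA_\FF=\AAA.
\]

Grade $I_Q\Sigma$ by $G/\cc G$, giving $f$ degree $\xi$ if $f(g)(m)=0$ for $mg\notin\xi$. Since $I_P\Sigma$ is finitely generated, $\HH$ inherits a grading. The standard intertwining operators and $x-{}^sx$ preserve degrees, and $\lambda(n,\phi)$ has degree $n\,\cc G$. Replacing $B$ by a homogeneous component, we may assume that $r(x-{}^sx)$ is homogeneous of the same degree as $\hat s$.

If $r=0$, we conclude as before. If not, some element of $\Lambda$ has the same degree as $\hat s$, so we may change $\hat s$ to be represented in $\cc G$. Then $s^2$ is a power of $h$ fixed by $s$, so $s^2=1$. Scale $\hat s$ so that $\hat s^2=1$, and choose a lift $\theta\in\wh\Lambda$ of $h$ with $\hat s\theta\hat s=\theta^{-1}$. Now $r\in\C(\theta)$ and $J_{\hat s}^2=j$.

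Since $r(\theta-\theta^{-1})=B\theta-\theta^{-1}B$ is holomorphic, the only poles of $r$ in $\C^\times$ are simple poles at $\theta=\pm1$. Hence $r+{}^sr$ is holomorphic, and so is
\begin{equation}\label{eq:res}
j-r\,{}^sr=B^2-(r+{}^sr)B.
\end{equation}
If $j$ is constant, it follows that $r$ is holomorphic. Then so is $J_{\hat s}$, which proves (a).

Suppose that $\alpha$ is relevant. By \eqref{eq:res}, $j$ has poles only at $\theta=\pm1$. After replacing $\theta$ by $\pm\theta^{\pm1}$, we therefore have
\begin{equation}\label{eq:theta}
X=\theta,\qquad\text{or}\qquad X=\theta^2\ \text{ and }\ b=1.
\end{equation}
As $j=c\,{}^sc$, equation \eqref{eq:res} shows that at each of $\theta=\pm1$ the residues of $r$ and $c$ agree up to sign.

The involutions under consideration are the $\pm\theta^k\hat s$, and passing to such an involution multiplies $r$ by $\pm\theta^k$. Since $c(R_{\hat s}-1)=B-(r+c)$, the involution $\hat s$ is good exactly when $r+c$ is holomorphic. So good involutions exist. They form one orbit under $\theta^2$ if $c$ has two poles, and one orbit under $\theta$ if $c$ has one pole. By \eqref{eq:theta}, this is (b).
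\end{proof}

\subsection{The affine Weyl group}
Let $\wh{\mathcal S}$ be the set of all $X_\alpha^k\hat s$, with $\alpha$ relevant, $\hat s$ $\alpha$-good, and $k\in\Z$. Put $\bq(X_\alpha^k\hat s)=a_\alpha b_\alpha$ for $k$ even, and $\bq(X_\alpha^k\hat s)=a_\alpha/b_\alpha$ for $k$ odd. Conjugating by $\hat s$ shows that $\alpha$ and $-\alpha$ have the same good involutions. So by Lemma \ref{lem:rankone}, $\bq$ is well defined. Both $\wh{\mathcal S}$ and $\bq$ are invariant under $\wh W$, and $\bq>1$.

The set $\wh{\mathcal S}$ maps injectively to a set of affine reflections of $\aaa$, whose mirrors form a locally finite $\wt W$-stable family. These reflections generate an affine Weyl group $\Waff$, normal in $\wt W$, which has no other reflections \cite[V.3]{Bo}.

Let $\Delta$ be the set of simple roots of $\Phi\rel\cap\Phi_P$. For $\alpha\in\Delta$ choose an $\alpha$-good $s_\alpha$. Their mirrors meet in a point $o$, whose stabilizer $W_0$ in $\Waff$ they generate. Through $o$ there passes a good mirror in every relevant direction. We take as fundamental alcove the one at $o$ in the positive chamber, and let $\Omega$ be its stabilizer in $\wt W$. Thus $\wt W=\Waff\rtimes\Omega$.

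\begin{lem}
The subgroup of $\wh W$ generated by $\wh{\mathcal S}$ maps isomorphically onto $\Waff$.
\end{lem}

\begin{proof}
A braid relation between simple reflections $s,t$ can be written $s=uru^{-1}$, where $u=ts\cdots$ and $r\in\{s,t\}$. Lift each letter to $\wh{\mathcal S}$. Both sides then lie in $\wh{\mathcal S}$ and have the same image, so they are equal. This gives a section of $\Waff$. Its image contains $\wh{\mathcal S}$, since every reflection is conjugate to a simple one.
\end{proof}

We identify $\Waff$ with this normal subgroup of $\wh W$. It contains the $X_\alpha$, and $\wh W=\Waff\rtimes\wh\Omega$.

\subsection{The isomorphism}
Let $\wh W^+$ be the stabilizer of $\Delta$ in $\wh W$. Let $\bq'$ be either $\bq$ or the constant function $q$. Correspondingly, let $(a'_\alpha,b'_\alpha)$ be $(a_\alpha,b_\alpha)$ or $(q,1)$. For $\alpha\in\Delta$ put
\[
T_\alpha=\GG_{a'_\alpha,b'_\alpha}(X_\alpha^{-1})(s_\alpha-1)+a'_\alpha b'_\alpha\in\C[\wh W]_\FF.
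\]

\begin{lem}\label{lem:BL}
The $T_\alpha$ satisfy the braid relations, and so define elements $T_v$ for $v\in W_0$. The span $\HH(\bq')$ of the $gT_v$, for $g\in\wh W^+$ and $v\in W_0$, is an algebra isomorphic to $\HH(\Waff,\bq')\rtimes\C[\wh\Omega]$. Its center is $\ZZ^\sss$.
\end{lem}

\begin{proof}
Let $W'$ be the group of affine transformations of the essential quotient of $\aaa$ that preserve the mirrors and $\bq$. Then $W'=\Waff\rtimes\Omega'$ with $\Omega'$ finite. Suppose that a good mirror in every relevant direction passes through a point $o'$. Then the translation from $o$ to $o'$ lies in $W'$. Hence $W'=\Lambda'\rtimes(W_0\rtimes\Gamma_0)$, where $\Lambda'$ is the lattice of translations and $\Gamma_0$ fixes $o$ and preserves $\Delta$.

So $\HH'=\HH(\Waff,\bq')\rtimes\Omega'$ is the affine Hecke algebra of a root datum with lattice $\Lambda'$ and roots $X_\alpha$, extended by $\Gamma_0$. We use its Bernstein--Lusztig presentation \cite[3.7--3.9, 5.2]{Lu89}. It says that $\HH'$ has basis $\theta_x\gamma T_v$, and that it embeds in the localization of $\C[W']$ at the nonzero $W'$-invariant Laurent polynomials in the $X_\alpha$, by
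\[
\theta_x\mapsto x,\qquad\gamma\mapsto\gamma,\qquad T_{s_\alpha}\mapsto(s_\alpha+1)\GG_{a'_\alpha,b'_\alpha}(X_\alpha)-1=T_\alpha.
\]

This embedding respects the gradings by $\Omega'$. For an $\Omega'$-graded algebra $E$, put $E^\natural=\bigoplus_{\omega\in\Omega}E_{\bar\omega}\otimes\C\hat\omega\subseteq E\otimes\C[\wh\Omega]$, where $\bar\omega$ is the image of $\omega$ in $\Omega'$. Then $\C[W']^\natural=\C[\wh W]$ and $\HH'^\natural=\HH(\Waff,\bq')\rtimes\C[\wh\Omega]$. The image of $\HH'^\natural$ is $\HH(\bq')$, because $\wh W^+$ is the preimage of $\Lambda'\rtimes\Gamma_0$.

Multiplying out a reduced expression gives
\begin{equation}\label{eq:tri}
T_v\in\prod_{\alpha\in\Phi\rel,\ \alpha>0,\ v^{-1}\alpha<0}\GG_{a'_\alpha,b'_\alpha}(X_\alpha^{-1})\cdot v+\sum_{v'<v}\ZZ^\ttt_\FF\,v',
\end{equation}
for the Bruhat order of $W_0$. Thus $\HH(\bq')$ spans $\C[\wh W]_\FF$ over $\FF$, and meets $\AAA_\FF$ in $\AAA$. The center of $\C[\wh W]_\FF$ is $\FF$, since $W^\sss$ acts faithfully on $\ZZ^\ttt_\FF$. So the center of $\HH(\bq')$ is $\AAA\cap\FF=\ZZ^\sss$.
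\end{proof}

\begin{thm}\label{thm:structure}
We have $\HH=\HH(\bq)\cong\HH(\Waff,\bq)\rtimes\C[\wh\Omega]$.
\end{thm}

\begin{proof}
Suppose that $Q$ and $P$ have the same relevant positive roots. Then $R_{Q|P}$ is an isomorphism $I_P\Sigma\to I_Q\Sigma$, by Lemma \ref{lem:rankone}(a). In particular $\wh W^+\subseteq\HH$. For $\alpha\in\Delta$, we can choose such a $Q$ for which $\alpha$ is simple, by taking a chamber adjacent to a generic point of the wall defined by $\alpha$. Conjugating by $R_{Q|P}$ shows that $T_\alpha\in\HH$. Thus $\HH(\bq)\subseteq\HH$.

The number $d(w)-\dim P$ counts the hyperplanes $\ker\alpha$ that separate the chambers of $P$ and $wP$, with weights $\dim U_\alpha$. If $\beta$ is relevant and $\ker\beta$ separates them, then $d(s_\beta w)<d(w)$. To see this, join the chambers by a generic segment and reflect the part beyond $\ker\beta$. Hence $d(gv')<d(gv)$ when $g\in\wh W^+$ and $v'<v$. By \eqref{eq:tri},
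\[
gT_v\in\C^\times J_{gv}+\sum_{d(w)<d(gv)}\AAA_\FF J_{\hat w}.
\]
Every element of $W^\sss$ is the image of some $gv$. By Lemma \ref{lem:lead}, we can therefore remove the leading terms of an element of $\HH$, one at a time, by subtracting elements of $\HH(\bq)$.
\end{proof}

\section{Parameters of the Hecke algebra}

The following completes the proof of Theorem \ref{thm:hecke}.

\begin{thm}\label{thm:param}
For every relevant $\alpha$, the numbers $a_\alpha b_\alpha$ and $a_\alpha/b_\alpha$ lie in $q^\Z$.
\end{thm}

These numbers are determined by the function $z\mapsto j_\alpha(\sigma\otimes\delta_{P\cap M_\alpha}^z)$. This function does not change if we replace $G$ by the derived group of $M_\alpha$, and $\sigma$ by a constituent of its restriction. So in this section, $G$ is semisimple and $M$ is maximal. Then $\AAA=\C[\theta^{\pm1}]$, with $\theta$ as in \eqref{eq:theta}.

If $X=\theta^2$, we replace $(a,1)$ by $(\sqrt a,\sqrt a)$. In either case we then have $a\geq b\geq1$, $a>1$, and
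\begin{equation}\label{eq:j}
\frac{j(\theta)}{j(0)}=\frac{(1-a\theta)(1-a^{-1}\theta)(1+b\theta)(1+b^{-1}\theta)}{(1-\theta^2)^2}.
\end{equation}
We must show that $q_0=a/b$ and $q_1=ab$ are powers of $q$.

By Theorem \ref{thm:structure}, $\HH$ is generated by $T_1=T_\alpha$ and $T_0=a\theta T_1^{-1}$. It is the Iwahori--Hecke algebra of the infinite dihedral group with parameters $q_0,q_1$. Let $u_i=(2T_i+1-q_i)/(q_i+1)$, an involution. There are four characters of $\HH$:
\[
\begin{array}{c|cccc}
(u_0,u_1)&(-1,-1)&(1,-1)&(1,1)&(-1,1)\\\hline
\theta&a^{-1}&-b^{-1}&a&-b
\end{array}
\]
The other simple modules have dimension two. On them $u_i$ has trace zero, and $\theta$ has eigenvalues $z^{\pm1}$.

Choose $m\in A_M$ that contracts $\bar U$. It acts on $\Sigma$ as a scalar multiple of $\vartheta^e$, where $e>0$ and $\vartheta\in\{\theta,\theta^{-1}\}$. Let $\sigma_z$ be the point of $\Irr^\ttt(M)$ at which $\vartheta=z$. Since $s$ fixes $\sigma_1$ and inverts $A_M$, the scalar is $\pm1$, and the central character of $\sigma_1$ has finite order. In particular, $\sigma_z$ is unitary exactly when $|z|=1$.

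\begin{lem}
The numbers $q_0$ and $q_1$ are rational.
\end{lem}

\begin{proof}
Choose the Haar measure so that compact open subgroups have rational volume. Write $I_P\Sigma$ as a direct summand of some $C_c^\infty(G/K')^N$. Then $h\in\HH$ defines a matrix over the Hecke algebra of $(G,K')$. Let $f_h$ be its trace, and put $t(h)=f_h(1)$.

If $h$ is idempotent, then $t(h)$ depends only on the class of its image in $K_0$ of the category of smooth representations. On the class of $\ind_{K'}^G\rho$, this functional takes the value $\dim\rho/\mathrm{vol}(K')$. These classes generate $K_0$, by Bartels--L\"uck \cite{BL}; the rational statement, which suffices here, goes back to Dat \cite{Da00}. Hence $t(1)$, $t(u_0)$ and $t(u_1)$ are rational.

For admissible $\pi$, the trace of $f_h$ on $\pi$ is the trace of $h$ on the corresponding $\HH$-module. By Casselman's criterion \cite[4.4.6]{Ca}, the square-integrable representations in the block correspond to the characters with $\vartheta=z_1:=a^{-1}$ and, if $b>1$, with $\vartheta=z_2:=-b^{-1}$. Let $d_1,d_2$ be their formal degrees, with $d_2=0$ if $b=1$, and let $\chi_1,\chi_2$ be the characters. The Plancherel formula \cite[VIII.1.1]{Wa} gives a constant $\kappa>0$ such that
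\begin{equation}\label{eq:planch}
t(h)=\frac\kappa2\int_{|z|=1}\tr(h\mid V_z)\frac{j(0)}{j(z)}\frac{dz}{2\pi iz}+d_1\chi_1(h)+d_2\chi_2(h).
\end{equation}
Here $V_z$ is the module of $I_P\sigma_z$. Taking residues, we find for $n\geq0$ that
\[
t(\vartheta^n)=\kappa\,\delta_{n,0}+(d_1-d_1')z_1^n+(d_2-d_2')z_2^n,
\]
where
\[
d_1'=\kappa\frac{q_0q_1-1}{(1+q_0)(1+q_1)},\qquad d_2'=\kappa\frac{q_1-q_0}{(1+q_0)(1+q_1)}.
\]

We claim that $t(\vartheta^{en})=0$ for large $n$. Take a small $K'$ with an Iwahori factorization. Let $f_n$ be the projection to the block of the characteristic function of $K'm^nK'$. The projection of the characteristic function of $K'$ has compact support, so $f_n(1)=0$ for large $n$. By Jacquet's lemma \cite[\S4.1]{Ca}, the trace of $f_n$ on $\pi$ is a multiple of the trace of $m^n$ on $(r_{\bar P}\pi)^{K'\cap M}$. So it is a multiple of the trace of $\vartheta^{en}$ on the module of $\pi$, by a nonzero factor independent of $\pi$. The Plancherel formula now gives the claim.

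If $a>b$, it follows that $d_i=d_i'$. If $a=b$, then $q_0=1$ and $d_1+d_2=d_1'+d_2'$. In both cases $t(1)=\kappa$. By \eqref{eq:planch},
\[
t(u_1)=\pm(d_1+d_2)=\pm\kappa\frac{q_1-1}{q_1+1},
\]
and if $a>b$, then $t(u_0)=\pm(d_1-d_2)=\pm\kappa(q_0-1)/(q_0+1)$. The lemma follows.
\end{proof}

\begin{lem}\label{lem:unit}
The numbers $q_0$ and $q_1$ lie in $p^\Z$.
\end{lem}

\begin{proof}
Let $\ell\neq p$ be prime, and identify $\C$ with $\overline\Q_\ell$. A supercuspidal representation is integral if and only if its central character is \cite[II.4.12]{Vi}. So $\sigma_z$ is integral if and only if $z$ is a unit.

Suppose that $a$ or $b$ is not a unit. Then some character of $\HH$ has $\vartheta=z$ with $|z|_\ell<1$. The corresponding irreducible representation $\pi$ has $r_{\bar P}\pi=\sigma_z$. Its Jacquet modules vanish for all proper parabolic subgroups not conjugate to $\bar P$.

Apply the Cartan decomposition and Casselman's asymptotics \cite[4.3.3]{Ca}. Each matrix coefficient is supported on $C\{m^n:n\geq0\}C$ for some compact set $C$. For large $n$, the sequence $\langle\pi(m^n)v,\tilde v\rangle$ is geometric, with ratio $\pm\delta_{\bar P}^{1/2}(m)z^e$. As $\delta_{\bar P}(m)$ is a power of $p$, every coefficient is $\ell$-adically bounded. Working over a finite extension of $\Q_\ell$ where $\pi$ is defined, we see that any nonzero vector generates an admissible lattice.

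But an irreducible representation is integral if and only if its supercuspidal support is \cite[Corollary 1.6]{DHKM}, and $\sigma_z$ is not integral. So $a$ and $b$ are units at every $\ell\neq p$. Since $q_0,q_1$ are positive rational numbers, we are done.
\end{proof}

\begin{lem}\label{lem:cong}
The integer $q-1$ divides $(q_0-1)^2$ and $(q_1-1)^2$.
\end{lem}

\begin{proof}
Let $\ell^r>1$ be the exact power of a prime $\ell$ dividing $q-1$. Identify $\C$ with $\overline\Q_\ell$, and let $C\subset F^\times$ be cyclic of order $\ell^r$. Choose an $M$-stable $\overline\Z_\ell$-lattice $\mathcal L$ in $\sigma_1$.

\emph{A chain of subgroups.}
Let $\nu$ be a cocharacter of $A_M$ with positive weights on $\Lie U$. For $d$ a power of $\ell$, let $G_d$ be the connected centralizer of $\nu(\mu_d)$. Let $P_d=MU_d$ and $\bar P_d=M\bar U_d$ be its intersections with $P$ and $\bar P$. Then $G_1=G$, and $G_d=M$ for large $d$. If $G_d\neq M$, it is reductive with compact center and maximal Levi subgroup $M$.

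The action of $\nu$ on $G_d$ factors through the $d$th power map. This gives an action of $C$ on $G_d$, trivial on $M$, in which $\zeta$ acts on the weight $i$ space by $\zeta^{i/d}$.

Identify $U$ and $\bar U$ with their Lie algebras by $\nu$-equivariant isomorphisms of varieties. These preserve Haar measures, and identify $U_d$ with the sum of the weight spaces whose weights are divisible by $d$. Normalize the measures on $U_d$ and $\bar U_d$ so that graded lattices have volume in $q^\Z$. Such volumes are congruent to $1$ modulo $\ell^r$.

Let $\varphi$ be a locally constant, compactly supported function with values in $\mathcal L$. Write its integral as a sum over the cosets of a small graded lattice, and collect the orbits. We obtain the following, and likewise for $\bar U_d$.
\begin{enumerate}[(i)]
\item If $\varphi$ is invariant under a subgroup $C'\subseteq C$, then $\int_{U_d}\varphi\equiv\int_{U_{d\ell}}\varphi$ modulo $|C'|$. Indeed, $C$ permutes freely the cosets that do not meet $U_{d\ell}$.
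\item If $\varphi$ is $C$-invariant, and $\varphi(u)\equiv0$ modulo the order of the stabilizer $C_u$ for every $u\in U_{d\ell}$, then $\int_{U_{d\ell}}\varphi\equiv0$ modulo $\ell^r$. Indeed, each coset contains a point with the same stabilizer as the coset.
\end{enumerate}

\emph{The congruence.}
Let $v\colon M\to\Z$ be the surjection with kernel $\cc M$ and $v(m)>0$. Let $\tau$ be $\mathcal L[Y^{\pm1}]$, with the action of $M$ twisted by $Y^v$. With unnormalized induction, consider the standard operators
\[
\Ind_{P_d}^{G_d}\tau\xrightarrow{\ J_d\ }\Ind_{\bar P_d}^{G_d}(\tau\delta_{P_d}^{-1})\xrightarrow{\ J_d'\ }\Ind_{P_d}^{G_d}\tau.
\]
They are rational in $Y$, and their composite is a scalar $j_d(Y)$. They are given by integrals over $\bar U_d$ and $U_d$. Each $Y$-coefficient of the integrands is compactly supported, and the resulting Laurent series, in $Y$ or $Y^{-1}$, are the expansions of these rational functions \cite[IV.1]{Wa}.

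By the proof of Lemma \ref{lem:rankone} for $G_d$, the operators become holomorphic after multiplication by $1-m^2$, where $m$ acts through the normalized inducing representation. This factor is $1$ minus a unit times $Y^{2v(m)}$. So there is a common denominator $E\in1+Y\overline\Z_\ell[Y]$ for all the $J_d$ and $J'_d$. The operators $EJ_d$ and $EJ_d'$ preserve the integral structures.

Choose a $C$-invariant $f\in\Ind_{P_d}^{G_d}\tau$ whose value at $1$ is a primitive vector of $\mathcal L$. For instance, make $f$ constant on a graded lattice in $\bar U_d$ and zero on the rest of $\bar U_d$. Put $\varphi=EJ_df$ and $\varphi_0=EJ_{d\ell}(f|_{G_{d\ell}})$. Both are $C$-invariant.

For $u\in U_{d\ell}$, the function $\bar u\mapsto f(\bar uu)$ is $C_u$-invariant. So (i), applied to each coefficient, gives $\varphi(u)\equiv\varphi_0(u)$ modulo $|C_u|$. By (i) and (ii),
\[
E^2j_d\,f(1)=E\int_{U_d}\varphi\equiv E\int_{U_{d\ell}}\varphi\equiv E\int_{U_{d\ell}}\varphi_0=E^2j_{d\ell}\,f(1)\pmod{\ell^r}.
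\]
Since $j_d=1$ for large $d$, we get $j_1\equiv1$ modulo $\ell^r$ in $\overline\Z_\ell[[Y]]$.

\emph{Conclusion.}
Up to a constant, $j_1$ is \eqref{eq:j}, with $\theta$ replaced by a unit times a positive power of $Y$. Comparing constant terms shows that the constant is congruent to $1$. Put $A=a+a^{-1}$ and $B=b+b^{-1}$. Then
\[
(1-A\theta+\theta^2)(1+B\theta+\theta^2)\equiv(1-\theta^2)^2,
\]
so $\ell^r$ divides both
\[
A-B=\frac{(q_0-1)(q_1-1)}{a}\qquad\text{and}\qquad AB-4=\frac{(q_0-1)^2}{q_0}+\frac{(q_1-1)^2}{q_1}.
\]
Use the first if $q_0-1$ and $q_1-1$ have the same valuation, and the second otherwise. In both cases $\ell^r$ divides each $(q_i-1)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:param}]
Write $q=p^f$ and, by Lemma \ref{lem:unit}, $q_i=p^n$. Put $d=\gcd(f,n)$. By Lemma \ref{lem:cong}, $p^f-1$ divides $\gcd(p^f-1,p^n-1)^2=(p^d-1)^2$. Hence $f<2d$, so $f=d$ divides $n$.
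\end{proof}

\section{Reduction to depth zero}

\subsection{Unipotent diagrams}
Label each node $s$ of the Coxeter diagram of $\Waff$ by the positive integer $\log_q\bq(s)$.

Let $H$ be a simply connected, absolutely simple group that splits over an unramified extension. Let $J$ be a parahoric subgroup, and $\rho$ a cuspidal unipotent representation of its reductive quotient. Then $(J,\rho)$ is a depth-zero type, and $\End_H(\ind_J^H\rho)$ is the Iwahori--Hecke algebra of a labelled affine diagram. These diagrams are listed in \cite[\S7]{Lu95} and \cite[\S11]{Lu02}.

Call a connected labelled diagram \emph{unipotent} if its labels are proportional to those of an entry in these tables. The second half of Lusztig's conjecture says that each component of the diagram of $\sss$ is unipotent. We need the following facts from the tables.

Constant labellings occur, and so does every labelling of $\wt A_1$. Every unipotent labelling by integers is an integral multiple of an entry. Finally, the non-constant entries that have a nontrivial symmetry are the following.
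\begin{itemize}
\item $\wt C_n$ with labels $(a,1,\dots,1,a)$. Here $H$ has type $C$ for $a$ odd and $D$ for $a$ even, and $J$ consists of two isomorphic pieces at the ends of the local Dynkin diagram.
\item $\wt C_n$ with labels $(a,2,\dots,2,a)$, $a$ odd. Here $H$ has type ${}^2A$, and $J$ consists of two isomorphic pieces at opposite sides of the circle.
\item $\wt C_3$ with labels $(1,4,4,1)$. Here $H$ has type $E_7$ and $J$ has type $D_4$.
\item $\wt B_n$, $n\geq2$, with label $a$ at the node opposite the fork and $1$ elsewhere. Here $H$ has type $B$ or $D$, and $J$ lies at the end opposite a fork that Frobenius fixes.
\item $\wt B_n$, $n\geq2$, with an odd label at that node and $2$ elsewhere. Here $H$ has type $D$, Frobenius is an involution reversing the diagram, and $J$ lies in the middle.
\end{itemize}
In each case the symmetry has order two. It is induced by an automorphism of the absolute local Dynkin diagram that commutes with Frobenius and preserves $J$: the one that exchanges the two pieces, flips $\wt E_7$, or exchanges the nodes of the free forks. In each case $\rho$ is the only cuspidal unipotent representation of $J$.

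\begin{lem}\label{lem:Hplus}
Let $(\Waff,\bq')$ be a labelled affine Coxeter system with unipotent components and with automorphism group $\Omega'$. There is an $F$-group $H^+$ with simply connected semisimple identity component $H$, a depth-zero type $(J,\rho)$ of $H$, and a finite group $\Gamma=H^+(F)/H(F)=H^+/H$ surjecting onto $\Omega'$, such that
\[
\End_{H^+(F)}\bigl(\ind_J^{H^+(F)}\rho\bigr)\cong\HH(\Waff,\bq')\rtimes\C[\wh\Gamma]
\]
for some central extension $\wh\Gamma$. Each class in $\Gamma$ has a representative normalizing $(J,\rho)$. If $\bq'=q$, then $H$ can be taken split.
\end{lem}

\begin{proof}
We first construct $H^+$. By taking products and wreath products, we may assume that the diagram is connected. Restriction of scalars from an unramified extension multiplies the labels by its degree, so we may assume that the diagram is an entry of the tables. If $\Omega'=1$, take $H^+=H$.

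If all labels are $1$, let $H$ be split, $J$ an Iwahori subgroup, and $\rho$ trivial. Consider the group of automorphisms of $H$ generated by the pinned automorphisms, Tits's lifts of the simple reflections, and the values of the cocharacters of the adjoint torus at a uniformizer $\varpi$. It is an extension of $\Waff\rtimes\Omega'$ by a finite group. The preimage $\Gamma$ of $\Omega'$ is finite, and we take $H^+=H\rtimes\Gamma$.

In the remaining cases, use the diagram automorphism above. Over the maximal unramified extension, the automorphisms of $H$ inducing it form a torsor under an Iwahori subgroup of the adjoint group. By Lang's theorem, one of them, $\psi$, is defined over $F$. Some even power $\psi^N$ is conjugation by an element $h\in H(F)$. As $\psi(h)h^{-1}$ is central, we may assume $\psi(h)=h$ after enlarging $N$. Take $H^+=(H\rtimes\psi^\Z)/\langle h^{-1}\psi^N\rangle$.

In all cases, the stabilizer of the fundamental alcove in $H^+(F)$ surjects onto $\Gamma$ and normalizes $(J,\rho)$. Its intersection with $H(F)$ is contained in $J$. Its elements give units in the endomorphism algebra, well defined up to scalars, and these form $\wh\Gamma$. Conjugation by them permutes the supports of the generators $T_s$. It permutes the $T_s$ themselves, since the quadratic relations fix the scalars when $\bq'(s)\neq1$.
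\end{proof}

\subsection{Construction of $G^0$}

\begin{prop}\label{prop:realize}
Let $(\Waff,\bq')$ be as in Lemma \ref{lem:Hplus}. Let $\Omega\to\Omega'$ be a homomorphism from a finitely generated group, and $\wh\Omega$ a virtually abelian central extension of $\Omega$ by $\C^\times$. Then the category of right modules over $\HH(\Waff,\bq')\rtimes\C[\wh\Omega]$ is a direct factor of the category of depth-zero representations of a reductive $F$-group $G^0$. The identity component of $G^0$ is the product of $H$ and a split torus.
\end{prop}

\begin{proof}
Put $\Omega_1=\Omega\times_{\Omega'}\Gamma$. Let $\wh\Omega_1$ be its central extension with class $[\wh\Omega]-[\wh\Gamma]$. This class vanishes on a subgroup of finite index, so it has finite order. Hence it comes from a central extension $\wt\Omega$ of $\Omega_1$ by a finite cyclic group $Z$, through a character $\epsilon$ of $Z$.

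The group $\wt\Omega$ is finitely generated and virtually abelian. Choose a normal lattice $Y$ of finite index, in the kernel of $\wt\Omega\to\Gamma$. Let $T$ be the split torus with cocharacter lattice $Y$, and put
\[
T^+=(T\rtimes\wt\Omega)/\{(y(\varpi)^{-1},y):y\in Y\},\qquad G^0=H^+\times_\Gamma T^+.
\]
Then $G^0$ has identity component $H\times T$, and $T^+(F)=\cc T\rtimes\wt\Omega$.

Let $\Pi$ be compactly induced from the representation $\rho\otimes1\otimes\epsilon$ of $J\times\cc T\times Z$. Consider the representations of $G^0(F)$ that lie in the block of $(J,\rho)$ on $H$, are trivial on $\cc T$, and on which $Z$ acts by $\epsilon$. They form a direct factor of depth zero, with finitely generated projective generator $\Pi$.

The algebra $\End(\Pi)$ is spanned by the tensors, with equal degrees in $\Gamma$, in
\[
\bigl(\HH(\Waff,\bq')\rtimes\C[\wh\Gamma]\bigr)\otimes\C[\wh\Omega_1].
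\]
The classes $\pm[\wh\Gamma]$ cancel, so $\End(\Pi)\cong\HH(\Waff,\bq')\rtimes\C[\wh\Omega\times_{\Omega'}\Gamma]$. Averaging over the finite normal subgroup $\ker(\Gamma\to\Omega')$ gives a central idempotent. It cuts out $\HH(\Waff,\bq')\rtimes\C[\wh\Omega]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:center}]
Apply Proposition \ref{prop:realize} to the groups $\Waff$ and $\wh\Omega$ of $\sss$, with $\bq'=q$. By Lemma \ref{lem:BL}, the resulting category has center $\ZZ^\sss$. This ring is a domain, so the category is a block.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
By Theorem \ref{thm:param}, the labels are integers. If the components are unipotent, apply Proposition \ref{prop:realize} with $\bq'=\bq$, and use Theorem \ref{thm:structure}.

In cases (a) and (c), the components are unipotent by \cite[Theorems B, C, E, F]{So2}. The parameters $(q_\alpha,q_{\alpha*})$ there are our $(a,b)$, before the normalization that follows Theorem \ref{thm:sil}. In case (b), a component has constant labels, or has type $\wt A_1$, or has type $\wt F_4$. The first two kinds are always unipotent, and the last is by \cite[Theorem F]{So2}.
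\end{proof}

\section{Connected groups do not suffice}

\begin{lem}\label{lem:rigid}
Let $\sss$ and $\sss_0$ be inertial classes of connected reductive groups with $\ZZ^\sss\cong\ZZ^{\sss_0}$. Suppose that $W^\sss$ contains no reflection of $\aaa$. Then there is an isomorphism $W^\sss\cong W^{\sss_0}$ under which their representations $\aaa$ and $\aaa_0$ are equivalent.
\end{lem}

\begin{proof}
The universal cover of $\Irr^\ttt(M)$ is an affine space $\C^d$. The lifts of the elements of $W^\sss$ form a group $E$, an extension of $W^\sss$ by a lattice of rank $d$. The action on this lattice is faithful, and is dual to $\aaa$ over $\mathbb{R}$.

By the Chevalley--Shephard--Todd theorem, the smooth locus of $\C^d/E$ is the image of the set of points whose stabilizer is generated by reflections. This set is simply connected, as its complement has codimension at least two. By \cite{Ar}, the smooth locus has fundamental group $E/E_{\mathrm{ref}}$, where $E_{\mathrm{ref}}$ is generated by the reflections in $E$. If $E_{\mathrm{ref}}\neq1$, it contains a nonzero translation, and the quotient is virtually abelian of rank less than $d$.

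For $\sss$ we have $E_{\mathrm{ref}}=1$. Comparing ranks, the same holds for $\sss_0$, so $E\cong E_0$. The lattices correspond, since each is the largest abelian normal subgroup of finite index.
\end{proof}

\begin{prop}\label{prop:refl}
Let $\sss_0=[M,\sigma]_H$ be a depth-zero class of a connected reductive group $H$, in residual characteristic $p$. Suppose that $w\in W^{\sss_0}$ has order a power $n\geq5$ of $p$, and fixes no nonzero vector of $\aaa$. Then $W^{\sss_0}$ contains a reflection.
\end{prop}

\begin{proof}
By \cite[\S6]{MP}, $[M,\sigma]_M$ has a type $(M_x,\rho_M)$, unique up to conjugacy. Here $x$ is a point of the building of $M$ lying over a vertex $[x]$ of the reduced building, and $M_x$ is its stabilizer. The restriction of $\rho_M$ to the parahoric subgroup $M_{x,0}$ is a sum of cuspidal representations of the reductive quotient. Let $\rho_0$ be one of them.

Thus $W^{\sss_0}$ is the image of the stabilizer of $([x],\rho_M)$ in $N_H(M)$. Represent $w$ by an element $g$ of this stabilizer. Multiplying by an element of $M_x$, we may assume that $g$ fixes $\rho_0$. It acts on the affine space $x+\aaa$ in the building of $H$ with linear part $w$, so it fixes a point $y$.

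Choose a simple factor $H'$ of the simply connected cover of the derived group, such that the component of $w$ in $H'$ has order $n$. Replacing the field by a finite extension, we may treat $H'$ as absolutely simple. For $z\in x+\aaa$, let $H'_z$ be the parahoric subgroup and $\mathsf H_z$ its finite reductive quotient. These finite groups have a common Levi subgroup $\mathsf M$, coming from $M$. The constituents of $\rho_0$ on $\mathsf M$ are cuspidal and form one $M_{x,0}$-orbit, which $g$ preserves. Let $\rho$ be one of them.

We claim that for some $z$, the group $\mathsf M$ is a maximal Levi subgroup of $\mathsf H_z$, and the Harish-Chandra induction of $\rho$ has constituents of different degrees.

Suppose first that $H'$ is not an inner form of type $A$. Then the Kottwitz group of its adjoint group is killed by $12$, so $g^{12}$ acts through the adjoint parahoric subgroup at $y$. Take a regular embedding $\mathsf H_y\subseteq\wt{\mathsf H}$ into a group with connected center, with corresponding Levi subgroup $\wt{\mathsf M}$. Then $g^{12}$ acts as an element of $\wt{\mathsf H}$ normalizing $\wt{\mathsf M}$, and $M_{x,0}$ acts through $\wt{\mathsf M}$.

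Let $\tilde\rho$ be a cuspidal representation of $\wt{\mathsf M}$ above $\rho$. By Clifford theory, $g^{12}$ twists $\tilde\rho$ by a character of $\wt{\mathsf H}/\mathsf H_y$, a group of order prime to $p$. Since $n\nmid12$, a nontrivial power of $w$ fixes $\tilde\rho$ in the relative Weyl group.

By \cite[Theorem 8.6]{Lu84}, the stabilizer of $\tilde\rho$ is a Coxeter group whose Hecke parameters are positive powers of $p$. So there is a Levi subgroup in which $\wt{\mathsf M}$ is maximal, and in which $\tilde\rho$ induces to two constituents whose degrees differ by a nontrivial power of $p$. The $p$-parts of degrees are unchanged on restriction to a normal subgroup of index prime to $p$. This gives the claim, for some $z$ near $y$.

Now suppose that $H'=\mathrm{SL}_r(D)$. Let $\wt{\mathsf M}=\prod\mathrm{GL}_{m_i}(k_D)$ be the corresponding group for $\mathrm{GL}_r(D)$, and let $\tilde\rho=\bigotimes\rho_i$ lie above $\rho$. Then $g$ twists $\tilde\rho$ by a character of the residue field composed with the reduced norm. So a power of $g$ with exponent prime to $p$ fixes $\tilde\rho$, and it permutes the factors nontrivially. Hence $\rho_i$ and $\rho_j$ are Galois conjugate for some $i\neq j$.

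The walls in $x+\aaa$ that join these two factors realize every Galois twist. At a generic point $z$ of a suitable wall, we are therefore inducing $\rho_i\otimes\rho_i$ to $\mathrm{GL}_{2m_i}(k_D)$. The two constituents have degrees in the ratio $|k_D|^{m_i}$, and the claim follows as before.

Take $z$ as in the claim, and a generic point $z'$ of $x+\aaa$ near $z$. Let $\mathcal K$ and $\mathcal K'$ be the products of $M_x$ with the images in $H$ of $H'_z$ and $H'_{z'}$. Inflate $\rho_M$ to $\mathcal K'$ and induce it to $\mathcal K$. On the image of $H'_z$, which is normal, the result has constituents of different degrees. So it is reducible.

By Mackey's formula and cuspidality, $\rho_M$ is then fixed by an element of $H'_z$ that represents the nontrivial element of the relative Weyl group of $\mathsf M$ in $\mathsf H_z$. This element normalizes $M$, fixes $[x]$, and acts on $\aaa$ as a reflection.
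\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
The group of principal units of $F$ has $\Z_p$ as a quotient. So there is a character $\eta$ of $F^\times$ whose restriction to the units has order $n$. Let $T$ be the diagonal torus of $\mathrm{SL}_n$, and put
\[
\chi(t_1,\dots,t_n)=\prod_i\eta(t_i)^i,\qquad\sss=[T,\chi]_{\mathrm{SL}_n}.
\]
A permutation $w$ lies in $W^\sss$ if and only if $w(i)-i$ is constant modulo $n$. Thus $W^\sss$ is generated by an $n$-cycle. This cycle fixes no nonzero vector of $\aaa$, and none of its powers is a reflection.

Suppose that $\ZZ^\sss$ is the center of a depth-zero block $\sss_0$ of a connected group in residual characteristic $p$. By Lemma \ref{lem:rigid}, $W^{\sss_0}$ has the same properties as $W^\sss$. This contradicts Proposition \ref{prop:refl}.
\end{proof}

\begin{thebibliography}{AFMO2}

\bibitem[AFMO1]{AFMO1} J. D. Adler, J. Fintzen, M. Mishra, K. Ohara, \emph{Structure of Hecke algebras arising from types}, arXiv:2408.07801.

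\bibitem[AFMO2]{AFMO2} J. D. Adler, J. Fintzen, M. Mishra, K. Ohara, \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, arXiv:2408.07805.

\bibitem[AM]{AM} J. D. Adler, M. Mishra, \emph{Regular Bernstein blocks}, arXiv:1909.09966.

\bibitem[Ar]{Ar} M. A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968).

\bibitem[BL]{BL} A. Bartels, W. L\"uck, \emph{Algebraic $K$-theory of reductive $p$-adic groups}, arXiv:2306.03452.

\bibitem[Be]{Be} J. Bernstein, \emph{Le ``centre'' de Bernstein}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[Bo]{Bo} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres IV--VI, Hermann, 1968.

\bibitem[Ca]{Ca} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

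\bibitem[Da00]{Da00} J.-F. Dat, \emph{On the $K_0$ of a $p$-adic group}, Invent. Math. 140 (2000).

\bibitem[Da05]{Da05} J.-F. Dat, \emph{$\nu$-tempered representations of $p$-adic groups, I}, Duke Math. J. 126 (2005).

\bibitem[DF]{DF} J.-F. Dat, J. Fintzen, \emph{Parametrization and reduction to depth zero of $\overline\Z[\frac1p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).

\bibitem[He11]{He11} V. Heiermann, \emph{Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques}, Selecta Math. 17 (2011).

\bibitem[He17]{He17} V. Heiermann, \emph{Local Langlands correspondence for classical groups and affine Hecke algebras}, Math. Z. 287 (2017).

\bibitem[HL]{HL} R. Howlett, G. Lehrer, \emph{Induced cuspidal representations and generalised Hecke rings}, Invent. Math. 58 (1980).

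\bibitem[Lu84]{Lu84} G. Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Stud. 107, 1984.

\bibitem[Lu89]{Lu89} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).

\bibitem[Lu95]{Lu95} G. Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups}, Internat. Math. Res. Notices (1995).

\bibitem[Lu02]{Lu02} G. Lusztig, \emph{Classification of unipotent representations of simple $p$-adic groups, II}, Represent. Theory 6 (2002).

\bibitem[Lu20]{Lu20} G. Lusztig, \emph{Open problems on Iwahori--Hecke algebras}, preprint, 2020.

\bibitem[Mo]{Mo} L. Morris, \emph{Tamely ramified intertwining algebras}, Invent. Math. 114 (1993).

\bibitem[MP]{MP} A. Moy, G. Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).

\bibitem[Oh]{Oh} K. Ohara, \emph{On parameters of Hecke algebras for $p$-adic groups}, arXiv:2505.16040.

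\bibitem[Ro98]{Ro98} A. Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).

\bibitem[Ro09]{Ro09} A. Roche, \emph{The Bernstein decomposition and the Bernstein centre}, in Ottawa lectures on admissible representations of reductive $p$-adic groups, Fields Inst. Monogr. 26, 2009.

\bibitem[Si]{Si} A. Silberger, \emph{Special representations of reductive $p$-adic groups are not integrable}, Ann. of Math. 111 (1980).

\bibitem[So1]{So1} M. Solleveld, \emph{Endomorphism algebras and Hecke algebras for reductive $p$-adic groups}, arXiv:2005.07899.

\bibitem[So2]{So2} M. Solleveld, \emph{Parameters of Hecke algebras for Bernstein components of $p$-adic groups}, arXiv:2103.13113.

\bibitem[TV]{TV} D. Treumann, A. Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

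\bibitem[Vi]{Vi} M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Progr. Math. 137, 1996.

\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).

\end{thebibliography}

\end{document}
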